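\documentclass[leqno,preprint,1p,times]{elsarticle}

\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{frontmatter}

\title{P\'olya's bound for Neumann eigenvalues up to the factor $1.15$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Neumann eigenvalue of every open set of finite measure in $\R^d$, $d\geq2$, is at most $1.15$ times the bound conjectured by P\'olya. In the plane the factor is $1.115$ and in three dimensions it is $1.141$, where Kr\"oger's inequality gives $2$ and $1.842$. Nothing is assumed about the boundary or the topology, and the result extends to densities. The trial functions are solutions of a first-order matrix system in one of the variables, and they are counted by a phase. The other variables are controlled by a nonlinear interpolation inequality. The conjectured factor $1$ is not reached.
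\end{abstract}

\begin{keyword}
Neumann eigenvalues \sep P\'olya's conjecture \sep Kr\"oger's inequality \sep Pr\"ufer phase

\MSC[2020] primary 35P15 \sep secondary 34C10 \sep 26D10
\end{keyword}

\end{frontmatter}

\section{Introduction}
\subsection{P\'olya's conjecture}
Let $\Omega\subset\R^d$, $d\geq2$, be a nonempty open set of finite measure $|\Omega|$. For $k=0,1,2,\ldots$ put
$$
\mu_k(\Omega)=\inf_{\substack{S\subset H^1(\Omega)\\ \dim S=k+1}}\ \sup_{0\neq u\in S}
\frac{\int_\Omega|\nabla u|^2}{\int_\Omega u^2},
\qquad
N_\Omega(\lambda)=\#\{k\geq 0:\mu_k(\Omega)<\lambda\}.
$$
If $H^1(\Omega)$ is compactly embedded in $L^2(\Omega)$, then $0=\mu_0\leq\mu_1\leq\cdots$ are the eigenvalues of the Neumann Laplacian. We shall not need this compactness. Denote the volume of the unit ball of $\R^d$ by $\omega_d$, and let $W_d=\omega_d/(2\pi)^d$. On bounded Lipschitz domains Weyl's law states that $N_\Omega(\lambda)\sim W_d|\Omega|\lambda^{d/2}$ as $\lambda\to\infty$. P\'olya's conjecture \cite{Polya} asserts that
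\begin{equation}
\label{eq:polya}
N_\Omega(\lambda)\geq W_d|\Omega|\lambda^{d/2}\quad(\lambda>0),
\qquad\text{equivalently}\qquad
\mu_k(\Omega)\leq\Big(\frac{k}{W_d|\Omega|}\Big)^{2/d}\quad(k\geq1).
\end{equation}

The conjecture is known for $k=1$ \cite{Szego,Weinberger} and $k=2$ \cite{BH}. For all $k$ it is known for tiling domains \cite{Polya,Kellner}, for certain products \cite{Laptev}, for the disc \cite{FLPS} and for balls \cite{Li}; see \cite{HJLW} for further results. Very recently it was proved for simply connected planar Lipschitz domains \cite{NeumannSC}, after Tang and Wang \cite{TW} had proved the Dirichlet counterpart. It remains open for general planar domains with holes, and for general domains in three dimensions.

\subsection{Bounds for arbitrary domains}
For arbitrary domains the standard substitute for (\ref{eq:polya}) is Kr\"oger's inequality \cite{Kroger,Laptev},
\begin{equation}
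\label{eq:kroger}
N_\Omega(\lambda)\geq\frac{2}{d+2}\,W_d|\Omega|\lambda^{d/2}.
\end{equation}
It follows from a sharp bound for sums of eigenvalues, and the factor $2/(d+2)$ is lost in passing from sums to single eigenvalues. Lower-order corrections to the bound for sums were found in \cite{HS}. For convex planar domains Filonov \cite{Filonov} raised the factor $1/2$ to $0.627\ldots$, and for convex domains in any dimension Frank and Larson \cite{FL} extended the sharp bound to some Riesz means of order less than one. In the Dirichlet problem the leading constant for arbitrary domains has recently been improved by Wang and Xie \cite{WX}, and to $2/3$ in the plane by Speciel \cite{Speciel}. We know of no published improvement of the leading constant in (\ref{eq:kroger}) for arbitrary domains.

The aim of this paper is to replace $2/(d+2)$ by a much larger constant. We prove that
\begin{equation}
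\label{eq:main}
N_\Omega(\lambda)\geq c_d\,W_d|\Omega|\lambda^{d/2}
\end{equation}
for all $\Omega$ and all $\lambda>0$, where
\begin{equation}
\label{eq:cd}
c_d=\frac{a_d}{b_d},\qquad
a_d=\frac{4\,\omega_{d-1}}{(d+1)\,\omega_d},\qquad
b_d=\frac{49}{60}+\frac{2}{15(d+3)}+\frac{18}{5(d+3)(d+5)}.
\end{equation}
Here $c_2=0.897\ldots$ and $c_3=0.820\ldots$, against $0.5$ and $0.4$ in (\ref{eq:kroger}). In every dimension (\ref{eq:main}) gives
$$
\mu_k(\Omega)<1.15\,\Big(\frac{k}{W_d|\Omega|}\Big)^{2/d}\qquad(k\geq1).
$$
This falls short of (\ref{eq:polya}), which we do not prove.

In Section 2, we bound from below the number of negative directions of a quadratic form in one variable with matrix coefficients. The second-order equation of the form is replaced by a first-order system, whose eigenvalues are counted by the matrix Pr\"ufer phase.

In Section 3, we prove a lower bound for $\int\min(|\nabla g|^2,s^2g^2)$ whose constant is independent of the dimension. It controls all cross-sections of $\Omega$ at once, whatever their shape.

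In Section 4, we combine the two results and evaluate the constants. As in \cite{Kroger,Laptev} we use band-limited functions, but only in $d-1$ of the variables. The idea of treating one variable exactly and the others as matrix indices is due to Laptev and Weidl \cite{LW}, who used it for Lieb--Thirring inequalities.

In Section 5, we explain why the argument does not give the full conjecture.

\section{Phase of a first-order matrix system}
Let $M(y)$ and $V(y)$, $y\in\R$, be bounded measurable functions with values in the real symmetric $r\times r$ matrices. We assume throughout this section that
\begin{equation}
\label{eq:hyp}
\int_\R\|V(y)\|\,dy<\infty,\qquad M(y)+V(y)\leq 2I\quad\text{for almost every }y.
\end{equation}
Let $\mathcal{F}$ be the space of bounded Lipschitz functions $F:\R\to\R^r$ with $F'\in L^2$, and consider on $\mathcal F$ the form
\begin{equation}
\label{eq:q}
q[F]=\int_\R\big(\langle MF',F'\rangle-\langle VF,F\rangle\big)\,dy.
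\end{equation}

The matrix $M$ may be singular, and we do not use the Euler--Lagrange equation of $q$. Instead we let $A=V_+$ be the positive part of $V$. Since $2v^2-v^3\leq v$ for $v\geq0$, condition (\ref{eq:hyp}) gives
\begin{equation}
\label{eq:A}
A\geq0,\qquad A\geq V,\qquad AMA\leq A(2I-V)A=2A^2-A^3\leq A.
\end{equation}
Put $h(y)=\|V(y)\|+e^{-|y|}$ and $V_\sigma=V-\sigma hI$ for $\sigma\geq0$. We study the system
\begin{equation}
\label{eq:system}
F'=AP,\qquad P'=-V_\sigma F.
\end{equation}
Its coefficients are bounded and integrable. Hence every solution has limits at $\pm\infty$, is determined by its value at any one point of $[-\infty,\infty]$, and has $F\in\mathcal{F}$. We call $\sigma$ an \emph{eigenvalue} if there is a nonzero solution with $P(\pm\infty)=0$. The dimension of the space of solutions with $P(\pm\infty)=0$ is denoted by $m(\sigma)$.

Let $X$, $Y$ be the $r\times r$ matrices determined by
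$$
X'=AY,\qquad Y'=-V_\sigma X,\qquad X(-\infty)=I,\qquad Y(-\infty)=0.
$$
They are continuous in $(y,\sigma)\in[-\infty,\infty]\times[0,\infty)$, and $m(\sigma)=\dim\ker Y(+\infty,\sigma)$.

\begin{lemma}
\label{lem:phase}
The matrices $X\pm iY$ are invertible, and $U=(X-iY)(X+iY)^{-1}$ is unitary. Let $\theta(y,\sigma)$ be the continuous argument of $\det(X-iY)$ with $\theta(-\infty,\sigma)=0$. Then
\begin{equation}
\label{eq:phase}
\theta(+\infty,\sigma)\geq\int_\R\tr V_\sigma\,dy.
\end{equation}
\end{lemma}

\begin{proof}
We have
\begin{equation}
\label{eq:wronskian}
(X^TY)'=Y^TAY-X^TV_\sigma X,
\end{equation}
so $X^TY$ is symmetric. By uniqueness of solutions $\ker X\cap\ker Y=\{0\}$, so $G=X^TX+Y^TY$ is positive definite. The symmetry of $X^TY$ gives
$$
(X\pm iY)^*(X\pm iY)=G.
$$
This proves the first assertion and shows that $(X-iY)^{-1}=G^{-1}(X^T+iY^T)$. The real part of the identity $(X-iY)G^{-1}(X^T+iY^T)=I$ is
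\begin{equation}
\label{eq:partition}
XG^{-1}X^T+YG^{-1}Y^T=I.
\end{equation}
Since $(X-iY)'=AY+iV_\sigma X$, we obtain almost everywhere
\begin{align*}
\theta'
&=\operatorname{Im}\tr\big[G^{-1}(X^T+iY^T)(AY+iV_\sigma X)\big]\\
&=\tr\big[V_\sigma XG^{-1}X^T\big]+\tr\big[AYG^{-1}Y^T\big]\\
&=\tr V_\sigma+\tr\big[(A-V_\sigma)YG^{-1}Y^T\big],
\end{align*}
where the last step uses (\ref{eq:partition}). The final term is the trace of a product of two nonnegative matrices, so it is nonnegative. Integration gives (\ref{eq:phase}).
\end{proof}

The next lemma converts the phase into a count of eigenvalues.

\begin{lemma}
\label{lem:count}
It holds that
\begin{equation}
\label{eq:count}
\sum_{0<\sigma<2}m(\sigma)\geq\frac1\pi\int_\R\tr V\,dy.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $(0,2)$ contains only finitely many eigenvalues. Write the eigenvalues of the matrix $U(+\infty,\sigma)$ as $e^{-2i\varphi_j(\sigma)}$ with $0\leq\varphi_j(\sigma)<\pi$, $j=1,\ldots,r$. Since $\det U=e^{2i\theta}$, the number
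$$
\ell(\sigma)=\frac1\pi\Big(\theta(+\infty,\sigma)+\sum_{j=1}^r\varphi_j(\sigma)\Big)
$$
is an integer.

A vector $(X+iY)c$ is fixed by $U$ exactly when $Yc=0$. Hence exactly $m(\sigma_0)$ of the numbers $\varphi_j(\sigma_0)$ vanish. For $\sigma$ near $\sigma_0$, each of the corresponding numbers $\varphi_j(\sigma)$ is near $0$ or near $\pi$, and the sum of the others is continuous. Therefore
\begin{equation}
\label{eq:jump}
\ell(\sigma_0)\leq\ell(\sigma)\leq\ell(\sigma_0)+m(\sigma_0)\qquad\text{for $\sigma$ near $\sigma_0$}.
\end{equation}
Thus $\ell$ is locally constant away from the eigenvalues, and its values on the two sides of an eigenvalue $\sigma_0$ differ by at most $m(\sigma_0)$.

Now take $\sigma=2$. Then $-V_2\geq hI$, and (\ref{eq:wronskian}) gives
$$
X^TY(y)\geq\int_{-\infty}^yh\,X^TX\,dy'>0\qquad(-\infty<y\leq\infty).
$$
It follows that $m(2)=0$, that $X$ is invertible on $[-\infty,\infty]$, and by continuity that $\det X>0$. The matrix $\Lambda=YX^{-1}=(X^{-1})^T(X^TY)X^{-1}$ is symmetric and nonnegative, and
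$$
X-iY=(I-i\Lambda)X,\qquad U=(I-i\Lambda)(I+i\Lambda)^{-1}.
$$
Hence $\theta=-\tr\arctan\Lambda$, and the $\varphi_j(2)$ are the eigenvalues of $\arctan\Lambda(+\infty)$. This shows that $\ell(2)=0$.

For any $\sigma\in(0,2)$ which is not an eigenvalue, (\ref{eq:jump}) and Lemma \ref{lem:phase} now give
$$
\sum_{\sigma<\sigma'<2}m(\sigma')\geq\ell(\sigma)\geq\frac{\theta(+\infty,\sigma)}{\pi}
\geq\frac1\pi\int_\R\tr V\,dy-\frac{\sigma r}{\pi}\int_\R h\,dy.
$$
Letting $\sigma\to0$ we obtain (\ref{eq:count}).
\end{proof}

We can now return to the form $q$.

\begin{theorem}
\label{thm:1d}
Under the assumption (\ref{eq:hyp}), the form $q$ is negative definite on a finite-dimensional subspace of $\mathcal{F}$ whose dimension is at least $\pi^{-1}\int_\R\tr V\,dy$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:count} there are distinct positive eigenvalues $\sigma_1,\ldots,\sigma_p$ with $\sum_jm(\sigma_j)\geq\pi^{-1}\int\tr V$. For each $j$ let $(F_j,P_j)$ be any solution of (\ref{eq:system}) with $\sigma=\sigma_j$ and $P_j(\pm\infty)=0$. Integrating the derivative of $\langle F_i,P_j\rangle$ over $\R$, we find
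$$
\int_\R\big(\langle AP_i,P_j\rangle-\langle VF_i,F_j\rangle\big)\,dy=-\sigma_j\int_\R h\langle F_i,F_j\rangle\,dy.
$$
The left-hand side is symmetric in $i$ and $j$, so both sides vanish for $i\neq j$. Put $F=\sum_jF_j$ and $P=\sum_jP_j$. Then $F'=AP$, and (\ref{eq:A}) gives
$$
q[F]\leq\int_\R\big(\langle AP,P\rangle-\langle VF,F\rangle\big)\,dy=-\sum_{j=1}^p\sigma_j\int_\R h|F_j|^2\,dy.
$$
This is negative unless every $F_j$ vanishes, and in that case every $P_j$ vanishes too. Hence the functions $F$ form a space of dimension $\sum_jm(\sigma_j)$ on which $q$ is negative definite.
\end{proof}

\begin{remark}
The matrix Pr\"ufer phase and its relation to eigenvalues are classical; see \cite{Barrett} and \cite[Chapter 10]{Atkinson}. For $r=1$ and $M=1$, Theorem \ref{thm:1d} is a form of Calogero's lower bound for the number of bound states \cite{Calogero}. What matters below is that there is no additive error, which would otherwise grow with $r$. The proofs in \cite{TW,NeumannSC} also count eigenphases, for a different unitary operator attached to a simply connected planar domain.
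\end{remark}

\section{A nonlinear interpolation inequality}
In this section $n\geq1$, $s>0$, and $g\in C^2(\R^n)\cap H^2(\R^n)$ is real-valued. We write $\|\cdot\|$ for the norm of $L^2(\R^n)$ and $|D^2g|$ for the Hilbert--Schmidt norm of the Hessian. Put
\begin{equation}
\label{eq:KJ}
K=\int_{\R^n}\min\big(|\nabla g|^2,s^2g^2\big)\,dx,\qquad
J=\int_{\R^n}\big(|\nabla g|^2-s^2g^2\big)_+\,dx,
\end{equation}
so that $K+J=\|\nabla g\|^2$. We want a lower bound for $K$. To obtain it we write the integrand of $J$ as a divergence plus terms containing second derivatives.

Define a $C^1$ function by
$$
\psi(z)=
\begin{cases}
z-\frac13z^3, & \text{if } |z|\leq1,\\[1mm]
\frac23\sgn z, & \text{if } |z|>1,
\end{cases}
$$
so that $\psi'(z)=(1-z^2)_+$. At the points where $\nabla g\neq0$ put
$$
z=\frac{sg}{|\nabla g|},\qquad \nu=\frac{\nabla g}{|\nabla g|},\qquad g_{\nu\nu}=\langle D^2g\,\nu,\nu\rangle.
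$$

\begin{lemma}
\label{lem:identity}
It holds that
\begin{equation}
\label{eq:identity}
sJ=-\int_{\{\nabla g\neq0\}}|\nabla g|\,\Big(\psi(z)\Delta g+\big(\psi(z)-z\psi'(z)\big)g_{\nu\nu}\Big)\,dx.
\end{equation}
\end{lemma}

\begin{proof}
For $v\in\R$ and $p\in\R^n$ let $\Phi(v,p)=|p|\,\psi(v/|p|)\,p$ if $p\neq0$, and $\Phi(v,0)=0$. With $z=v/|p|$ and $\nu=p/|p|$ we have
$$
\frac{\partial\Phi_i}{\partial v}=\psi'(z)p_i,\qquad
\frac{\partial\Phi_i}{\partial p_j}=|p|\Big(\psi(z)\delta_{ij}+\big(\psi(z)-z\psi'(z)\big)\nu_i\nu_j\Big).
$$
These derivatives are $O(|p|)$ uniformly in $v$, and $|\Phi|\leq\frac23|p|^2$. Hence $\Phi$ is $C^1$ on all of $\R\times\R^n$, with zero derivative at $p=0$. The divergence of the vector field $\Phi(sg,\nabla g)$ therefore vanishes where $\nabla g=0$, and elsewhere equals
$$
s|\nabla g|^2\psi'(z)+|\nabla g|\,\Big(\psi(z)\Delta g+\big(\psi(z)-z\psi'(z)\big)g_{\nu\nu}\Big).
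$$
The field and its divergence are both integrable, so the divergence has integral zero. Since $|\nabla g|^2\psi'(z)=(|\nabla g|^2-s^2g^2)_+$, this is (\ref{eq:identity}).
\end{proof}

\begin{theorem}
\label{thm:interp}
The quantities (\ref{eq:KJ}) satisfy
\begin{equation}
\label{eq:interp}
\big(\|\nabla g\|^2-K\big)^2\leq\frac{9}{5s^2}\,K\,\|\Delta g\|^2.
\end{equation}
\end{theorem}

\begin{proof}
Let $\tau=\min(z^2,1)$. Then
$$
|\psi(z)|=\sqrt\tau\,\Big(1-\frac\tau3\Big),\qquad
|\psi(z)-z\psi'(z)|=\sqrt\tau\,\frac{2\tau}{3},\qquad
\tau|\nabla g|^2=\min\big(|\nabla g|^2,s^2g^2\big).
$$
Put $H=\big(\frac59|\Delta g|^2+\frac49|D^2g|^2\big)^{1/2}$. By Plancherel's theorem $\int|D^2g|^2=\|\Delta g\|^2$, so $\|H\|=\|\Delta g\|$. Since $|g_{\nu\nu}|\leq|D^2g|$, the Cauchy--Schwarz inequality in $\R^2$ gives
\begin{align*}
\Big(\Big(1-\frac\tau3\Big)|\Delta g|+\frac{2\tau}{3}|g_{\nu\nu}|\Big)^2
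&\leq\Big(\frac95\Big(1-\frac\tau3\Big)^2+\tau^2\Big)H^2\\
&=\Big(\frac95-\frac65\tau(1-\tau)\Big)H^2\leq\frac95H^2.
\end{align*}
Lemma \ref{lem:identity} then yields
$$
sJ\leq\frac{3}{\sqrt5}\int_{\{\nabla g\neq0\}}\sqrt\tau\,|\nabla g|\,H\,dx\leq\frac{3}{\sqrt5}\,K^{1/2}\|\Delta g\|,
$$
which is (\ref{eq:interp}).
\end{proof}

\begin{corollary}
\label{cor:section}
For every measurable $\chi:\R^n\to[0,1]$,
\begin{equation}
\label{eq:section}
\int_{\R^n}\chi\,\big(2g^2-|\nabla g|^2\big)\,dx\leq2\|g\|^2-\frac23\|\nabla g\|^2+\frac3{10}\|\Delta g\|^2.
\end{equation}
\end{corollary}

\begin{proof}
Take $s^2=2$. By (\ref{eq:interp}),
$$
\|\nabla g\|^2-K\leq\Big(K\cdot\frac9{10}\|\Delta g\|^2\Big)^{1/2}\leq\frac K2+\frac9{20}\|\Delta g\|^2.
$$
Hence $K\geq\frac23\|\nabla g\|^2-\frac3{10}\|\Delta g\|^2$. The left-hand side of (\ref{eq:section}) is at most $\int(2g^2-|\nabla g|^2)_+=2\|g\|^2-K$, and the claim follows.
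\end{proof}

\section{Bounds for Neumann eigenvalues}
It costs nothing to replace $\Omega$ by a \emph{density}, that is, an integrable function $\rho:\R^d\to[0,1]$. This is the relaxed problem studied by Bucur, Martinet and Oudet \cite{BMO}. For $\lambda>0$ let $N(\rho,\lambda)$ be the supremum of the dimensions of the subspaces of $C_c^\infty(\R^d)$ on which
$$
Q_{\rho,\lambda}[u]=\int_{\R^d}\rho\,\big(|\nabla u|^2-\lambda u^2\big)
$$
is negative definite. If $\rho=1_\Omega$, then restriction to $\Omega$ maps such a subspace injectively into $H^1(\Omega)$. Hence
\begin{equation}
\label{eq:minmax}
N_\Omega(\lambda)\geq N(1_\Omega,\lambda).
\end{equation}
A change of variables gives
\begin{equation}
\label{eq:scaling}
N(\rho,\lambda)=N\big(\rho(\,\cdot\,/\sqrt\lambda),1\big),\qquad
\int_{\R^d}\rho(\,\cdot\,/\sqrt\lambda)=\lambda^{d/2}\int_{\R^d}\rho,
\end{equation}
so it is enough to consider $\lambda=1$.

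Put $n=d-1$ and write the points of $\R^d$ as $(x,y)\in\R^n\times\R$. Let $B$ be the closed unit ball of $\R^n$, and let $\hat g$ denote the unitary Fourier transform in $x$. Let $\mathcal{P}$ be the real Hilbert space of real-valued $g\in L^2(\R^n)$ with $\hat g$ supported in $B$. Its elements are smooth, and they and all their derivatives are bounded and square integrable.

\begin{prop}
\label{prop:lift}
Let $\rho$ be a density and let $w$ be a positive, even, continuous function on $B$. Assume that for almost every $y$,
\begin{equation}
\label{eq:admissible}
\int_{\R^n}\rho(x,y)\big(2g(x)^2-|\nabla g(x)|^2\big)\,dx\leq2\int_Bw|\hat g|^2\,d\xi\qquad\text{for all }g\in\mathcal{P}.
\end{equation}
Then
\begin{equation}
\label{eq:lift}
N(\rho,1)\geq\frac{2}{(2\pi)^d}\int_B\frac{1-|\xi|^2}{w(\xi)}\,d\xi\ \int_{\R^d}\rho.
\end{equation}
\end{prop}

\begin{proof}
Let $e_1,e_2,\ldots$ be an orthonormal basis of $\mathcal{P}$, and define $g_j$ by $\hat g_j=w^{-1/2}\hat e_j$. These functions are real because $w$ is even. Since $B=-B$, the real and imaginary parts of any $L^2$ function with spectrum in $B$ belong to $\mathcal{P}$. Hence the $\hat e_j$ form an orthonormal basis of the complex space $L^2(B)$, and Parseval's identity gives, for every $x$,
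\begin{equation}
\label{eq:parseval}
\sum_{j=1}^\infty g_j(x)^2=\frac1{(2\pi)^n}\int_B\frac{d\xi}{w(\xi)},\qquad
\sum_{j=1}^\infty|\nabla g_j(x)|^2=\frac1{(2\pi)^n}\int_B\frac{|\xi|^2\,d\xi}{w(\xi)}.
\end{equation}

Fix $r\geq1$. For $1\leq i,j\leq r$ put
$$
M_{ij}(y)=\int_{\R^n}\rho(x,y)\,g_ig_j\,dx,\qquad
V_{ij}(y)=\int_{\R^n}\rho(x,y)\,\big(g_ig_j-\nabla g_i\cdot\nabla g_j\big)\,dx.
$$
These functions are bounded because $\rho\leq1$, and integrable because $\rho\in L^1$. If $c\in\R^r$ and $g=\sum_jc_jg_j$, then $\int_Bw|\hat g|^2=|c|^2$. So (\ref{eq:admissible}) gives $M+V\leq2I$, and (\ref{eq:hyp}) holds.

For $F\in\mathcal{F}$ with components $f_1,\ldots,f_r$, the function
$$
u(x,y)=\sum_{j=1}^rf_j(y)g_j(x)
$$
is bounded and Lipschitz, and $Q_{\rho,1}[u]=q[F]$. By Theorem \ref{thm:1d}, the form $Q_{\rho,1}$ is negative definite on a finite-dimensional space of such functions, of dimension at least $\pi^{-1}\int\tr V$.

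Since $\rho$ is integrable and bounded, cutting off and mollifying approximates any bounded Lipschitz function by elements of $C_c^\infty(\R^d)$ with respect to $\int\rho(|\nabla u|^2+u^2)$. Apply this to a basis of the space just found. The matrix of $Q_{\rho,1}$ stays negative definite when the approximation is close enough. Therefore
$$
N(\rho,1)\geq\frac1\pi\int_\R\tr V\,dy=\frac1\pi\int_{\R^d}\rho\sum_{j=1}^r\big(g_j^2-|\nabla g_j|^2\big).
$$
Let $r\to\infty$. By (\ref{eq:parseval}) and dominated convergence, the right-hand side tends to that of (\ref{eq:lift}).
\end{proof}

By Corollary \ref{cor:section} and Plancherel's theorem, the positive function
\begin{equation}
\label{eq:w}
w(\xi)=1-\frac13|\xi|^2+\frac3{20}|\xi|^4
\end{equation}
satisfies (\ref{eq:admissible}) for every density. This leads to the main result.

\begin{theorem}
\label{thm:main}
Let $d\geq2$ and let $c_d$ be given by (\ref{eq:cd}). For every density $\rho$ on $\R^d$ and every $\lambda>0$,
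\begin{equation}
\label{eq:density}
N(\rho,\lambda)\geq c_d\,W_d\,\lambda^{d/2}\int_{\R^d}\rho.
\end{equation}
In particular, every nonempty open set $\Omega\subset\R^d$ of finite measure satisfies
\begin{equation}
\label{eq:domain}
N_\Omega(\lambda)\geq c_d\,W_d|\Omega|\lambda^{d/2}\quad(\lambda>0),\qquad
\mu_k(\Omega)\leq c_d^{-2/d}\Big(\frac{k}{W_d|\Omega|}\Big)^{2/d}\quad(k\geq1).
\end{equation}
\end{theorem}

\begin{proof}
In polar coordinates,
$$
\int_B(1-|\xi|^2)|\xi|^{2j}\,d\xi=\frac{2n\,\omega_n}{(n+2j)(n+2j+2)}\qquad(j=0,1,2).
$$
The case $j=0$ reads $2\int_B(1-|\xi|^2)\,d\xi=a_d\omega_d$. The mean value of the function (\ref{eq:w}) with respect to the weight $1-|\xi|^2$ on $B$ is
$$
1-\frac{n}{3(n+4)}+\frac{3n(n+2)}{20(n+4)(n+6)}=b_d.
$$
By Jensen's inequality the mean value of $1/w$ is at least $1/b_d$. Hence
$$
2\int_B\frac{1-|\xi|^2}{w(\xi)}\,d\xi\geq\frac{a_d\omega_d}{b_d}=c_d\omega_d.
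$$
Proposition \ref{prop:lift} and (\ref{eq:scaling}) now give (\ref{eq:density}), and (\ref{eq:minmax}) gives the first inequality in (\ref{eq:domain}). The second is trivial if $\mu_k(\Omega)=0$. Otherwise it follows from the first with $\lambda=\mu_k(\Omega)$, for which $N_\Omega(\lambda)\leq k$.
\end{proof}

\subsection{Size of the constants}
It remains to compare $c_d$ with the constants in (\ref{eq:polya}) and (\ref{eq:kroger}).

\begin{corollary}
\label{cor:115}
For every $d\geq2$ we have $c_d>2/(d+2)$ and $c_d^{-2/d}<1.15$. Consequently
$$
\mu_k(\Omega)<1.15\,\Big(\frac{k}{W_d|\Omega|}\Big)^{2/d}
$$
for every nonempty open set $\Omega\subset\R^d$ of finite measure and every $k\geq1$.
\end{corollary}

\begin{proof}
From $\omega_{d+2}=2\pi\omega_d/(d+2)$ we get $a_{d+2}/a_d=(d+2)/(d+3)$. By (\ref{eq:cd}) the sequence $b_d$ is decreasing. Hence
\begin{equation}
\label{eq:recursion}
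c_{d+2}\geq\frac{d+2}{d+3}\,c_d.
\end{equation}
The table in the Appendix shows that $c_d>2/(d+2)$ for $d=2,3$. Since $(d+2)/(d+3)>(d+2)/(d+4)$, this extends to all $d$ by (\ref{eq:recursion}). The table also shows that $c_d>1.15^{-d/2}$ for $2\leq d\leq6$. For $d\geq5$ the factor in (\ref{eq:recursion}) is at least $7/8>1/1.15$, so this inequality extends to all $d$ as well.
\end{proof}

\begin{remark}
As $d\to\infty$ we have $c_d\sim\frac{60}{49}\sqrt{8/(\pi d)}$. The gain over (\ref{eq:kroger}) is therefore of order $\sqrt d$.
\end{remark}

\begin{example}
Let $\Omega$ be a planar open set of finite area, with any number of holes. Theorem \ref{thm:main} gives
$$
\mu_k(\Omega)\,|\Omega|\leq\frac{1987\pi^2}{1400}\,k<14.01\,k.
$$
The conjectured constant is $4\pi=12.56\ldots$, and Kr\"oger's is $8\pi=25.13\ldots$. In three dimensions the theorem gives
$$
N_\Omega(\lambda)\geq\frac{270}{329}\cdot\frac{|\Omega|\lambda^{3/2}}{6\pi^2}.
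$$
\end{example}

\section{Concluding remarks}
The two ingredients of the proof can be separated. The constant function $w=1$ satisfies (\ref{eq:admissible}) trivially, so Section 2 alone gives (\ref{eq:main}) with $a_d$ in place of $c_d$. In the plane this constant is $8/(3\pi)=0.848\ldots$. The further factor $1/b_d$ comes from Section 3, which uses the gradient term in (\ref{eq:admissible}) instead of discarding it.

We do not claim that (\ref{eq:w}) is the best choice, but no choice of $w$ that works for all densities can give P\'olya's conjecture through Proposition \ref{prop:lift}. Indeed, let the cross-sections of $\rho$ exhaust $\R^n$. Then (\ref{eq:admissible}) forces $w(\xi)\geq1-|\xi|^2/2$, whereas P\'olya's constant corresponds to $w(\xi)=(1-|\xi|^2)^{1/2}$, which is smaller for $\xi\neq0$. In the plane the constant obtainable in this way is at most
$$
\frac2\pi\int_{-1}^1\frac{1-\xi^2}{1-\xi^2/2}\,d\xi=\frac2\pi\Big(4-2\sqrt2\log(1+\sqrt2)\Big)<0.96.
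$$
Closing the remaining gap will need an additional idea.

\appendix
\section{}
The table lists the constants used in the proof of Corollary \ref{cor:115}. The column $c_d$ is rounded down, and the next two columns are rounded up. The last column is the eigenvalue factor given by (\ref{eq:kroger}), rounded down.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|cc|cc|cc}
$d$ & $a_d$ & $b_d$ & $c_d$ & $1.15^{-d/2}$ & $c_d^{-2/d}$ & $\big(\frac{d+2}{2}\big)^{2/d}$\\
\hline
$2$ & $8/(3\pi)$ & $1987/2100$ & $0.897$ & $0.870$ & $1.115$ & $2.000$\\
$3$ & $3/4$ & $329/360$ & $0.820$ & $0.811$ & $1.141$ & $1.842$\\
$4$ & $32/(15\pi)$ & $25/28$ & $0.760$ & $0.757$ & $1.147$ & $1.732$\\
$5$ & $5/8$ & $527/600$ & $0.711$ & $0.706$ & $1.146$ & $1.650$\\
$6$ & $64/(35\pi)$ & $1031/1188$ & $0.670$ & $0.658$ & $1.143$ & $1.587$
\end{tabular}
\end{center}

\end{document}
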